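\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{\mathsf T}
\newcommand{\pf}{\noindent{\bf Proof}\quad}
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Ferromagnetism from the Coulomb Hamiltonian:\\
A Periodic Chain of Hydrogen Atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We exhibit a periodic chain of protons in $\R^3$ whose neutral pieces have
ground states of total spin at least $N/6$, where $N$ is the number of
electrons. The lattice constant is fixed, and $N$ is arbitrarily large. The
Hamiltonian is the usual non--relativistic one, with clamped nuclei and
unscreened Coulomb forces.

The chain has strong bonds and weak bonds, so the different exchanges of
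electrons occur at different orders in one small parameter. We sum these
orders one after another by expansions that converge uniformly in $N$.
\end{abstract}

\section{Introduction}

The Coulomb Hamiltonian of electrons and nuclei does not act on spin.
Heisenberg \cite{He} proposed that it nevertheless produces ferromagnetism,
through the exchange of electrons. Problem 6 of Simon's list \cite{Si} asks
for a proof of this picture, or of an alternative, in a realistic quantum
system. We give such a proof for the ground states of a periodic chain of
hydrogen atoms.

The rigorous examples of ferromagnetism known to us begin with an effective
model. For the Hubbard model they are due to Nagaoka, Thouless, Lieb, Mielke,
and Tasaki; see the review \cite{Ta}, and \cite{KM,KNKA} for recent work.
Spontaneous magnetization at positive temperature has recently been announced
for the Heisenberg model \cite{OA}, where the spin coupling is assumed. For
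continuum electrons, Lieb and Mattis \cite{LM1} excluded ferromagnetism in one
space dimension, and Aizenman and Lieb \cite{AL} studied dynamics that permit
only even permutations.

Our mechanism is well known at the level of models. An antiferromagnet with
unequal sublattices has extensive spin \cite{LM2,Li}, and Ovchinnikov
\cite{Ov} proposed magnetic polymers on that basis. Herring \cite{Her} argued
that well separated atoms obey a Heisenberg Hamiltonian, and Thouless
\cite{Th} described the corrections as permutations. What has been missing is
control of the true Hamiltonian that is uniform in the number of atoms. We
know of no earlier proof of extensive ground state spin for a fixed periodic
arrangement of nuclei with Coulomb forces.

Our proof rests on two ideas. The first comes from Hagedorn and Joye
\cite{HJ}. They study a molecule whose middle atom has one strong bond and one
weak bond, and they tie the masses and the weakness of the second bond to
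powers of a single parameter. The different motions then appear at different
orders and can be solved for in turn. We clamp the nuclei and apply this
principle to the exchange of electrons. Our strong bonds have length $a$, our
weak bonds have length $2a$, and $\eps=e^{-a}$. Up to factors $\eps^{o(1)}$,
one expects the following energies:
$$
\begin{array}{lc}
\mbox{\bf Process}&\mbox{\bf Order}\\[1mm]
\mbox{atomic excitations and dispersion forces}&1\\
\mbox{exchange across a strong bond}&\eps^2\\
\mbox{exchange across a weak bond}&\eps^4\\
\mbox{ferromagnetic coupling of unpaired spins}&\eps^6\\
\mbox{direct exchange of unpaired spins}&\eps^8
\end{array}
$$

No finite number of orders can decide the question. Competing spin states
differ in energy by $O(N^{-2})$, while a truncation error grows like $N$. The
second idea is to remove each order exactly, by a convergent expansion whose
terms are operators attached to times. Our main results are the following:
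\begin{enumerate}
\item The imaginary time evolution is exactly a gas of exchanges, with bounds
that are uniform in $N$ and nearly sharp in the exponent.
\item After the strong bonds are summed, a ferromagnetic Heisenberg term
remains. Every other remaining term is smaller and vanishes on aligned spins.
\item Every ground state has total spin at least $N/6$.
\end{enumerate}

\noindent{\bf Remarks}
\begin{enumerate}
\item The electrons move in all of $\R^3$, so there is no conflict with
\cite{LM1}. The magnetization we establish is unsaturated, of the kind often
called ferrimagnetic.
\item The result concerns zero temperature and a structure that is periodic in
one direction. The nuclei are not in mechanical equilibrium, and we do not
compute how large $a$ must be. We do not treat crystals that are periodic in
two or three directions. For those, the sum in (\ref{sumu}) diverges.
\item The discretization of time is modeled on \cite{KT,Ya}, the path
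estimates on \cite{CS}, and the use of singlet pairs on the loop
representations of \cite{AN}. Section \ref{S5} resembles the norm estimates of
quantum stochastic calculus \cite{HP}.
\end{enumerate}

Section \ref{S2} specifies the chain and states the theorem. Section \ref{S3}
expands the electron paths, Section \ref{S4} sums the strong bonds, and
Section \ref{S5} controls the remaining spins.

\section{The Hamiltonian for the Chain}\label{S2}

We use atomic units. For $n=1,\dots,L$, the $n$th {\em cell} has protons at
the three {\em sites}
$$
F_n=(0,0,4na),\qquad B_n=(0,0,(4n+2)a),\qquad A_n=(a,0,(4n+2)a).
$$
The {\em strong bonds} $A_nB_n$ have length $a$. The {\em weak bonds}
$F_nB_n$ and $B_nF_{n+1}$ have length $2a$. All other distances are at least
$\sqrt5\,a$. We call the $F_n$ {\em free sites}. With $N=3L$, and $R$ running
over the sites,
$$
H\ =\ \sum_{i=1}^N\Big(-\frac12\Delta_i-\sum_R\frac1{|x_i-R|}\Big)
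\ +\ \sum_{i<j}\frac1{|x_i-x_j|}
$$
acts on $\bigwedge^NL^2(\R^3;\mathbb C^2)$. Let $E(S)$ be the bottom of its
spectrum in the subspace of total spin $S$.

\begin{theorem}\label{main}
There exists $a_0$, such that for all $a\ge a_0$, all $L$, and all possible
values $S<L/2$ of the total spin,
$$
E(S)\ \ge\ E(L/2)\ +\ \eps^7\ \frac{L/2-S}{L^2},\qquad \eps=e^{-a}.
$$
In particular, every ground state of $H$ lies in the subspace of total spin at
least $N/6$.
\end{theorem}

\noindent{\bf Remark}\quad Ground states exist by Zhislin's theorem \cite{Zh}.
They have the long range order $\langle{\bf S}^2\rangle\ge N^2/36$. A Zeeman
term $-hS_z$ lowers the ground state energy by at least $|h|N/6$, so the
magnetization survives the limit $N\to\infty$ followed by $h\to0$.

\medskip
From now on, $a$ is large, and
$$
r=\sqrt a,\qquad \tau=10\,a,\qquad \delta=10^{-3}.
$$
Positive constants $C$ and $c$ do not depend on $a$, $L$, or the time $\beta$
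below.

Smear two unit charges with a smooth radial profile of radius $a/8$, and let
$v_1$ be their interaction. Then $v_1$ is positive definite,
$0\le v_1\le C/a$, and $|\nabla v_1(x)|\le C(a+|x|)^{-2}$. The difference
$v_0=|x|^{-1}-v_1$ is non--negative and vanishes for $|x|\ge a/4$. We put
$V(x)=\sum_Rv_0(x-R)$. Up to a constant, the potential in $H$ is
\begin{equation}\label{split}
-\sum_iV(x_i)+\sum_{i<j}v_0(x_i-x_j)+\frac12\iint v_1(x-y)\,q(dx)\,q(dy),
\end{equation}
where $q=\sum_i\delta_{x_i}-\sum_R\delta_R$.

Let $h=-\frac12\Delta-v_0$ on the ball $|x|<r$, with Dirichlet conditions. Let
$\varphi>0$ be its normalized ground state, with energy $e_0$. Comparison with
hydrogen shows that $e_0=-\frac12+O(1/a)$, that the gap exceeds $1/4$, and
that $\varphi$ converges to the hydrogen ground state. Moreover,
\begin{equation}\label{iu}
e^{-t(h-e_0)}(x,y)\ =\ \varphi(x)\,\varphi(y)\,\big(1+O(e^{-ca})\big)
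\qquad\mbox{for}\quad t\ge\tau/3,
\end{equation}
uniformly in $x$ and $y$. To see this, put $d(x)=\min(1,r-|x|)$. Interior and
boundary estimates give $|e^{-h}f(x)|\le C\,d(x)\|f\|_2$. Harnack's inequality
along a chain of unit balls and Hopf's lemma give $\varphi\ge e^{-Cr}d$. The
spectral theorem then bounds the relative error by $e^{Cr-t/4}$.

We label the electrons by the sites. Fix a bounded function $g\ge0$ of compact
support on $\R^{3N}$, and let $\eta>0$ be small, depending on $g$, $L$, and
$a$, but not on $\beta$. For a spin vector
$\chi\in(\mathbb C^2)^{\otimes N}$, we set
\begin{equation}\label{trial}
\Phi=\prod_R\varphi(x_R-R)+\eta\,g,\qquad
\Psi_\chi=\sum_\pi\mbox{sgn}(\pi)\ \pi(\Phi\otimes\chi).
\end{equation}
The term $\eta g$ ensures that no low lying state escapes the analysis.

Below, $P_\pi$ moves the spin at $R$ to $\pi(R)$. For two spins, $P$ denotes
their transposition, and $\Pi=(1-P)/2$ projects onto their singlet.

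\section{The Expansion for the Electron Paths}\label{S3}

\subsection{Three Standard Estimates}

We call points of $\mathbb Z^2$ {\em boxes}. Two sets of boxes are
{\em separated} if their $\ell^\infty$ distance is at least 2. Consider objects
$\gamma$ in a measure space, each with a non--empty support $\Gamma(\gamma)$ in
a fixed finite set of boxes. Sums over unordered families of $n$ objects carry
the factor $1/n!$.

\begin{prop}\label{tools}
{\bf(a)} {\rm\cite{KP,Ue}} Let $z$ be a measure with values in a commutative
Banach algebra, and let $m(\gamma)\ge1$. Suppose
$\int_{\Gamma\ni b}m\,e^{2|\Gamma|}\,d\|z\|\le\alpha\le1/9$ for every box $b$.
Then the sum of $\prod z(d\gamma_i)$ over families with mutually separated
supports equals
$$
\exp\Big(\sum_{n\ge1}\frac1{n!}\int\phi(\gamma_1,\dots,\gamma_n)
\prod z(d\gamma_i)\Big),
$$
where $\phi$ is the Ursell coefficient, equal to $1$ for $n=1$. The terms of
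the exponent in which some support contains $b$ have total variation at most
$\alpha$, even after multiplication by $\prod m(\gamma_i)e^{|\Gamma_i|}$.

{\bf(b)} {\rm\cite{Br,Ue}} Let $w\ge0$ be a measure and $\kappa\ge0$ a
symmetric kernel with
$\int\kappa(\gamma,\gamma')e^{|\Gamma'|}w(d\gamma')\le|\Gamma|$. Then the sum
over finite trees of objects with a given root $\gamma$, with edge weights
$\kappa$ and weights $w$ at the other vertices, is at most $e^{|\Gamma|}$. In
particular, suppose $\int_{\Gamma\ni b}e^{3|\Gamma|}dw\le\alpha\le1/9$ for all
$b$. Then the families that cover $b$ and do not split into two separated parts
have total weight at most $\alpha$, even after multiplication by
$e^{2|\bigcup\Gamma_i|}$.

{\bf(c)} {\rm\cite{Br}} If $(u_{ij})$ is real and positive semidefinite, then
$$
\Big|\sum_{\rm connected\ graphs}\ \prod_{ij}(e^{-u_{ij}}-1)\Big|\ \le\
e^{\sum_iu_{ii}/2}\sum_{\rm trees}\ \prod_{ij}|u_{ij}|.
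$$
\end{prop}

The estimates in (a) use only absolute values, so the scalar proof applies to
an algebra. Our algebras consist of finite measures on finite multisets, with
the convolution induced by union. The elements of the multisets carry operators
attached to times. The symbol $\T$ maps a multiset to the product of all its
operators, with later times on the left, and is extended linearly. Thus, we
take exponentials in a commutative algebra and order the operators afterwards.

\subsection{Defects and Their Records}

By the Feynman--Kac formula,
$\langle\Psi_{\chi'},e^{-\beta H}\Psi_\chi\rangle$ is the integral of
$\mbox{sgn}(\pi)\langle\chi',P_\pi\chi\rangle$ against a positive measure on
permutations $\pi$ and $N$--tuples of paths. We multiply this measure by a
constant so that the potential becomes (\ref{split}) minus $Ne_0$.

Cut $[0,\beta]$ into {\em slices} of length $\tau$. Cut space into the
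{\em slabs} $(4n-1)a\le x_3<(4n+3)a$, with the first and last extended to
infinity. The box $(n,j)$ stands for slab $n$ during slice $j$. A
{\em segment} is the path of one electron during one slice. It is {\em tame}
at $R$ if it stays within distance $r$ of $R$.

A box is {\em regular} if exactly three segments meet it and they are tame at
the three different sites of its cell. In the terms with $\eta g$ at time $0$
or $\beta$, we declare every box of the first or last slice, respectively, to
be irregular. A {\em defect} $\gamma$ is an $\ell^\infty$ connected component
$\Gamma$ of the irregular boxes, together with its segments. The $v_0$ forces
act only within a defect, or between a tame electron of a regular box and its
own proton.

When a cell joins a defect, one electron enters at each of its sites. When the
cell drops out, one electron leaves at each site. This includes time $0$, when
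electron $R$ enters at $R$, and time $\beta$, when it leaves at $\pi(R)$.
Hence a defect is neutral at all times.

The path of an electron from its entry to its exit is a {\em passage}. A
passage is {\em faithful} if it ends at its entry site, at the first time that
site's cell drops out. Faithful passages have cost $0$. Any other passage from
$R$ to $R'$ has cost $\max(a,|R-R'|)$. Let $\ell(\gamma)$ be the total cost.

We now factor $\pi$. Each electron carries a site as its {\em name}, initially
its label. If an electron leaves a defect at $R$ with a name $R'\ne R$, it
trades names with the electron named $R$. We call this an {\em exchange} and
attach to it the operator $-P_{RR'}$. Simultaneous exits are handled in a
fixed order. By induction, the names within a defect are exactly its current
sites. The ordered product of all the exchanges is $\mbox{sgn}(\pi)P_\pi$.

The exchanges of one defect at the end of slice $j$ are given times in slice
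$j$, by ordering independent uniform random times. This does not change the
product, because different defects act on different sites during that slice.

If $\ell(\gamma)>0$, the {\em record} of $\gamma$ consists of $\Gamma$, $\ell$,
and the timed exchanges. It is {\em pure} if there are exactly two unfaithful
passages, and they cross one bond in opposite directions. For a multiset
$\omega$ of records, let $\ell(\omega)$ be the total cost and let
$|\omega|=\sum|\Gamma|$.

\begin{lemma}\label{geom}
A record has at most $\ell/a$ exchanges. A pure record has exactly one, across
its bond. Suppose $\omega$ is non--empty and is not a single pure record of a
strong bond. Then $\ell(\omega)\ge3a$. If its exchanges involve a free site,
then either $\omega$ is a single pure record of a weak bond, with $\ell=4a$, or
$\ell(\omega)\ge2\sqrt5\,a$. If they involve two free sites, then
$\ell(\omega)\ge8a$.
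\end{lemma}

\pf An electron on a faithful passage is never renamed. So every exchange is
caused by the end of an unfaithful passage, and involves only entry sites of
unfaithful passages. In a pure record, when the first of the two electrons
leaves, the other has already entered. One exchange then gives both their
final names.

Each site has as many exits as entries, so the passages with different
endpoints form closed circuits. Suppose an unfaithful passage begins and ends
at $R$. Then another unfaithful passage ended at $R$ in between. It either
began elsewhere or began at $R$ earlier. Repeating this, we see that $R$ lies
on a circuit. Thus every site involved in an exchange lies on a circuit.

A circuit has length at least $2a$. Unless it consists of two crossings of a
strong bond, its length is at least $3a$. A circuit through a free site either
consists of two crossings of a weak bond, or has length at least $2\sqrt5\,a$.
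Each additional unfaithful passage costs at least $a$. Finally, each free site
on a circuit accounts for length at least $4a$, since a passage between two
free sites has length at least $4a$. \ep

The goal of this section is the following representation.

\begin{prop}\label{paths}
Fix $K>0$. For large $a$, small $\eta$, and $\beta\in\tau\mathbb N$, there are
a number $Z>0$ and a measure $\rho$ on non--empty multisets of records, such
that
$$
\langle\Psi_{\chi'},e^{-\beta H}\Psi_\chi\rangle\ =\
Z\ \langle\chi',\T\exp(\rho)\,\chi\rangle .
$$
For every box $b$,
\begin{equation}\label{upper}
\int_{\omega\ {\rm covers}\ b}
e^{(1-4\delta)\ell(\omega)+K|\omega|}\,d|\rho|\ \le\ 1 .
\end{equation}
The restriction of $\rho$ to single records is non--negative. For every bond,
of length $D$, and every slice, the pure records that exchange this bond in
this slice have mass at least $a^{-C}e^{-2D}$.
\end{prop}

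\subsection{The Weight of a Defect}

Let $w(d\gamma)$ be the weight of a defect without the $v_1$ forces. It is the
Wiener measure of the passages, times the factor $\exp\int(V+e_0)\,dt$ for each
passage, times the factor from their $v_0$ repulsion. Each entry and exit
carries a factor $\varphi$, except for those covered by $\eta g$.

We call the balls of radius $r/2$ about the sites {\em cores}. Choose a smooth
map $\Theta$ of $\R^3$ that is radial about each site, collapses each core to
its center, and is the identity at distance $Cr$ from all the sites. We can
arrange that
$$
\|D\Theta\|\le1+\delta,\qquad \|D^2\Theta\|\le C/r,
$$
and that $r/4\le|\Theta(x)-R|\le r$ when $|x-R|=r$.

For a segment $X_t$, let $y$ be the diameter of the path $\Theta(X_t)$ plus
the time spent outside the cores. A segment that is not tame has $y\ge r/4$,
and it meets at most $Cy/r$ slabs. Define the size of a defect by
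$$
s(\gamma)\ =\ |\Gamma|\ +\ r^{-1}\sum_{\rm non\mbox{-}tame\ segments}y .
$$
All the charges of $\gamma$ stay within distance $Ca\,s(\gamma)$ of each of its
sites. For defects that contain $\eta g$, we add to $s$ a constant depending on
$g$ so that this remains true.

\begin{lemma}\label{defect}
For every box $b$,\quad
$\displaystyle\int_{\Gamma\ni b}e^{(1-4\delta)\ell+c\,r\,s}\,dw\ \le\ e^{-cr}$.
\end{lemma}

\pf We begin with one electron. Put
$$
W(x)=a^{-3}+\sum_Re^{-(1+1/a)|x-R|}.
$$
Then $a^{-3}\le W\le C$, and we claim that
$(\frac12\Delta+V+e_0)W\le(C/a)\,W$. Let $d$ be the distance to the nearest
site, so that $V\le1/d$. The nearest exponential contributes at most
$(C/a-1/(ad))\,e^{-(1+1/a)d}$. The other terms contribute at most $(C/a)W$
when $d\ge3$, and at most $(C/a)W+2a^{-3}/d$ when $d\le3$. This proves the
claim. Outside the cores, we also have $V\le2/r$ and
$|\nabla W|+|\Delta W|\le W/a$.

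Let $f=u\cdot\Theta$, where $u\in\R^3$ and $|u|\le1-2\delta$. Then $f$ is
constant on each core, $|\nabla f|\le1-\delta$, and $|\Delta f|\le C/r$. Since
$\frac12(1-\delta)^2+\frac\delta2<\frac12$, we obtain
$$
\Big(\frac12\Delta+V+e_0+\frac\delta2\,1_{\rm out}\Big)(We^f)\ \le\
\frac Ca\,We^f ,
$$
where $1_{\rm out}$ is the indicator function of the complement of the cores.
By It\^o's formula, for any stopping time $\vartheta\le t$,
\begin{equation}\label{mart}
{\mathbb E}_x\Big[\,e^{\int_0^t(V+e_0+\frac\delta21_{\rm out})}\
e^{f(X_\vartheta)-f(x)}\ W(X_t)\Big]\ \le\ e^{Ct/a}\,W(x).
\end{equation}
Here we use $f$ up to time $\vartheta$ and $0$ afterwards.

Take $f=\pm\Theta_i/2$, and stop when its increment first reaches a given
integer. Summing over the integers and the six choices of $f$ gives
\begin{equation}\label{osc}
{\mathbb E}_x\Big[\,e^{\int_0^\tau(V+e_0)}\ e^{cy}\ W(X_\tau)\Big]\ \le\
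C\,W(x).
\end{equation}
By the Markov property, this can be iterated over slices.

Now consider a passage from $R$ to $R'$ that lasts $d$ slices. If $R'\ne R$, we
use (\ref{mart}) with $u$ parallel to $R'-R$. If $R'=R$ and the passage is
unfaithful, the electron is outside the slab of $R$ at the end of some slice.
We then use (\ref{mart}) with $u$ along the third axis and sum over that slice
and the two signs of $u$. In both cases, the increment of $f$ is at least
$1-2\delta$ times the cost, minus $Cr$. We combine this with (\ref{osc}) by
H\"older's inequality, with exponents $1/(1-\delta)$ and $1/\delta$. For a
faithful passage, (\ref{osc}) suffices. Since $\varphi\le Ca^3W$ and
$\int\varphi W\le Ca$, the total weight of such passages, multiplied by
$\exp((1-4\delta)\,{\rm cost}+c\sum y)$, is at most
\begin{equation}\label{passage}
a^4\,C^{d}\,e^{-\delta|R-R'|/2}.
\end{equation}

Next we show that every box of a defect is paid for. Let $\nu$ be the sum of
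$(k-1)_+$ over its slices and sites, where $k$ is the number of segments tame
at that site. Two electrons that are tame at one site have repulsion at least
$1/(3r)$. So the repulsion contributes a factor at most
$e^{-\nu\tau/(3r)}\le e^{-3r\nu}$. By neutrality, the number of sites with
$k=0$, summed over slices, is $\nu$ plus the number of non--tame segments. An
irregular box meets a non--tame segment or has a site with $k\ne1$. Therefore
$$
s(\gamma)\ \le\ C\Big(\nu+r^{-1}\sum_{\rm non\mbox{-}tame}y\Big).
$$

We use this inequality to extract a factor $e^{-c'rs}$. We then drop the
repulsion and all constraints, which makes the passages independent. For given
$\Gamma$, the entries are fixed and the durations add up to $3|\Gamma|$. Summing
(\ref{passage}) over durations and exit sites gives at most
$(Ca^4)^{3|\Gamma|}$. There are at most $C^k$ connected sets of $k$ boxes that
contain $b$. The lemma follows for $c<c'/2$ and large $a$.

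For a defect that contains $\eta g$, at most $2N$ endpoints and $2L$ boxes are
exceptional. They change the estimates by a factor that depends only on $g$,
$L$, and $a$. A small $\eta$ absorbs it. \ep

\subsection{Inclusion of the Long Range Forces}

\noindent{\bf Proof of Proposition \ref{paths}}\quad
Call the defects and the regular boxes {\em vertices}. Let $q_v(t)$ be the
charge distribution of the vertex $v$ at time $t$, and set
$$
u(v,v')=\int dt\iint v_1(x-y)\,q_v(t,dx)\,q_{v'}(t,dy).
$$
This matrix is positive semidefinite, and the $v_1$ forces contribute the factor
$\exp(-\frac12\sum_{v,v'}u(v,v'))$.

Suppose a defect $v'$ contains the box $(n',j)$. It is neutral, so during slice
$j$ its potential in slab $n$ is at most
$C\,s(v')^3\,a^{-1}(1+|n-n'|)^{-2}$. For a regular box, the bound is
$C\,r\,a^{-2}(1+|n-n'|)^{-2}$. Every vertex has six charges per box. Put
$m(\gamma)=e^{(1-4\delta)\ell+K|\Gamma|}$. Summing over $n'$ and using Lemma
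\ref{defect}, we find for any fixed $K'$ that
\begin{equation}\label{sumu}
\sum_{v'\ \rm regular}e^{K'}|u(v,v')|\ +\
\int|u(v,\gamma)|\,m(\gamma)\,e^{K'|\Gamma(\gamma)|}\,w(d\gamma)\ \le\
\frac{C\,|\Gamma(v)|}{\sqrt a}.
\end{equation}
This remains true if $|u|$ is maximized over the paths in regular boxes.

By (\ref{iu}), the weight of a regular box, including $e^{-u(v,v)/2}$, is the
product of three things: the six factors $\varphi$ at its endpoints, a
probability measure on paths with those endpoints, and a factor $1+\zeta_v$ with
$|\zeta_v|\le Ca^{-1/2}$. We expand $\prod(1+\zeta_v)$. We also write
$\prod_{v<v'}e^{-u(v,v')}$ as a sum over partitions of the vertices into
blocks, where each block carries the sum over connected graphs.

Call a {\em piece} either a box with a factor $\zeta_v$, or a block that
contains a defect or at least two vertices. Group the pieces into the smallest
mutually separated families. Different families depend on different integration
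variables, and the regular boxes outside them integrate to 1. We thus have a gas
as in Proposition \ref{tools}(a). To each family we attach the multiset of
records of its defects.

In a block, the factor $e^{u(v,v)/2}$ of Proposition \ref{tools}(c) cancels the
self energy of each defect. It is at most 2 for a regular box. By (\ref{sumu}),
Lemma \ref{defect}, and the first part of Proposition \ref{tools}(b), the
pieces that cover a given box have total weight $o(1)$ as $a\to\infty$. This
includes the factors $m(\gamma)$ and $e^{3|\Gamma|}$. The second part of (b)
then verifies the hypothesis of (a), with $\alpha=o(1)$. The terms of the
exponent without records go into $Z$. The others form $\rho$, and they satisfy
(\ref{upper}).

Let $Z_0$ be the weight of the path configurations without records. The weight
of those with exactly one record is $Z_0$ times the restriction of $\rho$ to
single records. That restriction is therefore non--negative.

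It remains to prove the lower bound. Normalize the configurations without
records to a probability measure. Let $\Gamma_b$ be the support of the defect
that contains $b$, or the empty set if $b$ is regular. The expansion still
converges if we multiply the weights of the defects containing $b$ by
$e^{|\Gamma|}$, and only terms that cover $b$ change. Hence
${\mathbb E}\,e^{|\Gamma_b|}\le e^{2\alpha}$, and ${\mathbb E}|\Gamma_b|=o(1)$.

Fix a bond that meets cell $n$, and a slice $j$. With probability at least
$1/2$, the one or two boxes of the bond and all their neighbors are regular, and
$$
\sum_{n'}\frac{1+|\Gamma_{(n',j)}|}{(1+|n-n'|)^2}\ \le\ C .
$$
In such a configuration, replace the two tame segments at the ends of the bond
by segments of the following kind. Each stays tame for time $\tau/3$. It then
crosses in time $D$ from the unit ball about its proton to the unit ball about
the other proton, keeping within $a/2$ of the bond. It stays tame afterwards and
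ends at the other segment's endpoint. This produces exactly one record, and
that record is pure.

Each crossing contributes at least $a^{-C}e^{-D/2}$ from the heat kernel, and
$e^{e_0D}\ge c\,e^{-D/2}$ from the normalization. The attraction only helps. For
two independent Brownian bridges that cross in opposite directions, the expected
repulsion is at most
$C\int_0^D(\sqrt a+|2t-D|)^{-1}dt\le C\log a$. By Jensen's inequality, it costs
a factor $a^{-C}$. The displaced charge consists of two dipoles of length
$O(a)$. By the last display, the time integral of the $v_1$ energy changes by
$O(\tau/a)=O(1)$. With (\ref{iu}), the new weight is at least $a^{-C}e^{-2D}$
times the old one. \ep

\section{Inclusion of the Strong Bonds}\label{S4}

Let ${\cal K}=(\mathbb C^2)^{\otimes L}$. We call its factors {\em registers}.
The isometry $\iota:{\cal K}\to(\mathbb C^2)^{\otimes N}$ puts register $n$ at
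$F_n$ and a singlet on each $A_nB_n$. Group the slices into {\em long slices} of
length
$$
T=M\tau,\qquad M=\lceil\eps^{-2-\delta}\rceil ,
$$
and take $\beta\in T\mathbb N$. A {\em long box} $(n,k)$ is cell $n$ during
long slice $k$.

\begin{prop}\label{strong}
For a suitable $K$ and large $a$, there are a scalar $Z'$ and a finite measure
$\mu=\mu_0+\mu_1$ on non--empty lists of timed singlet projections $\Pi_{nn'}$
on ${\cal K}$, such that
$$
\iota^*\,\T\exp(\rho)\,\iota\ =\ Z'\ \T\exp(\mu).
$$
The measure $\mu_0$ is carried by single projections $\Pi_{n,n+1}$, with time
densities $-\lambda_n(t)\le-\eps^{4.1}/T$. Let $Q(t)\,dt$ be the integral, with
respect to $|\mu_1|$, of the sum of the projections in a list whose times lie
in $dt$. Then
$$
Q(t)\ \le\ \frac{C\,\eps^{4.4}}T\ \sum_{n=1}^{L-1}\Pi_{n,n+1}.
$$
Under $|\mu|$, the times of the projections have a bounded intensity, and so do
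the pairs of times within one list.
\end{prop}

\pf {\bf Order $\eps^2$.}\quad
Write $\rho=\rho_s+\rho'$, where $\rho_s$ is the restriction to single pure
records of strong bonds. The exchanges of $A_nB_n$ in $\rho_s$ have a time
density $J_n(t)$. By Proposition \ref{paths}, its integral over any slice lies
between $a^{-C}\eps^2$ and $\eps^{2-8\delta}$. Since $-P=2\Pi-1$,
$$
\exp\Big(\int J_n\,(-P)\Big)\ =\ e^{\int J_n}\,
\exp\Big(\int2J_n\,(\Pi-1)\Big).
$$
Up to a scalar, $\exp(\rho_s)$ therefore amounts to averaging over independent
Poisson processes, of rates $2J_n$, that apply the singlet projection to
$A_nB_n$. We call these projections {\em resets}. The probability that a given
long box has no reset is at most some $p$, with $p\to0$ as $a\to\infty$. Since
$\iota^*$ contains all the singlet projections, we may reset every strong bond
once more at time $\beta$.

We call the multisets integrated by $\rho'$ {\em clusters}. Fix a family of
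clusters and a realization of the resets. We apply their operators to $\iota$
in time order, and keep the result in the form
$$
c\ P_\sigma\,\iota\ O,\qquad |c|\le1 .
$$
Here $\sigma$ is a permutation of the sites, and $O$ is a time ordered product
of operators on ${\cal K}$. We say that {\em line} $n$ is at $\sigma(F_n)$, and
that {\em pair} $n$ has its ends at $\sigma(A_n)$ and $\sigma(B_n)$. The pair is
{\em home} if $\sigma$ fixes both $A_n$ and $B_n$, and is {\em away} otherwise.
The rules are as follows.
\begin{enumerate}
\item An exchange multiplies $\sigma$ by a transposition, and $c$ by $-1$.
\item A reset of $A_nB_n$ does nothing if pair $n$ is home. Otherwise there are
three cases.
\begin{itemize}
\item The two sites hold the two ends of one pair. Then the projection acts as
the identity.
\item Otherwise, if one site holds an end of a pair, the projection moves that
pair onto $A_nB_n$. The occupant of the other site moves to the former place of
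the pair's other end, and $c$ gains a factor $\pm1/2$. This is the identity
$\Pi_{12}(\xi_1\otimes{\rm singlet}_{23})
=\pm\frac12\,{\rm singlet}_{12}\otimes\xi_3$.
\item Both sites hold lines, say $n'$ and $n''$. Then $O$ gains the factor
$\Pi_{n'n''}$. These lines are now in a singlet, so we let them trade places
with pair $n$.
\end{itemize}
In each case a pair now occupies $A_nB_n$. We interchange its number with that
of pair $n$ if necessary, and orient it, at the cost of a sign. Pair $n$ is now
home.
\item After each step, if a line $n'\ne n$ is at $F_n$, we interchange the
numbers of lines $n$ and $n'$. Then $O$ gains the factor
$P_{nn'}=1-2\Pi_{nn'}$.
\end{enumerate}

A reset never displaces a pair that is home. After the final resets, $\sigma$ is
the identity, and $\iota^*$ leaves us with $c\,O$. An exchange sends at most two
pairs away, and each non--trivial reset brings one home. Rule 3 is used at most
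twice per step. So $O$ has at most eight factors per exchange.

Call cell $n$ {\em disturbed} if $\sigma$ does not fix its three sites. If line
$n$ is not at $F_n$, then by Rule 3, $F_n$ holds an end of a pair. Consequently,
\begin{equation}\label{count}
\#\,\{\mbox{disturbed cells}\}\ \le\ 3\ \#\,\{\mbox{pairs that are away}\}.
\end{equation}

Call a long box {\em active} if it meets the support of a record, or if its cell
is disturbed when it begins. Consider an $\ell^\infty$ connected component of
the active boxes. An exchange involves two sites of one component, because the
support of a record is connected. Rules 2 and 3 involve only disturbed cells
that are linked by $\sigma$. By induction in time, $\sigma$ permutes the current
sites of each component among themselves, and different components evolve
independently. In particular, each factor of $O$ acts on two registers whose
cells are active in one component at that time.

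We join components that meet the same cluster, and call the results
{\em polymers}. The resets outside the polymers have no effect and integrate to
1. The scalars $c$ multiply, and the clusters and resets of separated polymers
are independent. So we again have a gas as in Proposition \ref{tools}(a).

We give the factors of $O$ from one polymer and one long slice new times in that
slice, by ordering independent uniform times. This is allowed because separated
polymers use different registers in that slice. We expand each
$P=1-2\Pi$, and attach the resulting list of timed projections to the polymer.

\medskip\noindent{\bf Order $\eps^4$.}\quad
We verify convergence. For a cluster, put $\hat\ell=\ell-2a$. For a polymer, let
$\hat\ell$ be the sum over its clusters. By Lemma \ref{geom}, every cluster has
$\ell\ge3a$ and $\hat\ell\ge a$. We use Proposition \ref{tools}(a) with the
weight
$$
m\ =\ e^{(1-15\delta)\hat\ell}\ 2^{\#\,{\rm projections}} .
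$$
The expansion of the transpositions and the powers of 2 cost at most
$5^{8\ell/a}$ per cluster.

Let $\Gamma$ be the support of a polymer. Let $U\subset\Gamma$ consist of the
boxes that meet records, and let $U'\subset\Gamma\setminus U$ consist of the
remaining boxes that have no reset. If pair $n$ is away at the end of long slice
$k$, then $(n,k)\in U\cup U'$. Thus (\ref{count}) gives
$|\Gamma\setminus U|\le3|U|+3|U'|$. Fix a small constant $\theta$. Once
$p\le\theta^3$, the probability of the resets that are compatible with given
clusters and a given $\Gamma$ is at most
$$
\theta^{|\Gamma\setminus U|-3|U|}\sum_{U'\subset\Gamma}(p/\theta^3)^{|U'|}
\ \le\ (2\theta)^{|\Gamma\setminus U|}\ (2\theta^{-3})^{|U|}.
$$

We now apply Proposition \ref{tools}(b). The objects are the clusters, together
with single boxes of weight $2\theta$. We choose $\theta=e^{-3}/36$ and
$K=3+\log(2\theta^{-3})$. Since $|U|\le\sum|\omega|$, (\ref{upper}) shows that
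the clusters that cover a given long box contribute at most
$$
M\ \sup_{\ell\ge3a}\ e^{-(1-4\delta)\ell+(1-15\delta)(\ell-2a)}\ 5^{8\ell/a}
\ \le\ C\,e^{-2\delta a}.
$$
So the hypothesis of (a) holds for large $a$. The terms of the exponent without
projections go into $Z'$, and the others form $\mu$.

\medskip\noindent{\bf Order $\eps^6$.}\quad
Line $n$ can first be displaced only by an exchange at $F_n$. A factor of $O$
requires two displaced lines. So a polymer that produces a projection involves
at least two free sites. By Lemma \ref{geom}, a term of $\mu$ then has total
$\hat\ell\ge2\sqrt5\,a$, with one exception. The exception is a term made of one
polymer with exactly two clusters, each a single pure record of a weak bond,
whose free sites differ. We let $\mu_0$ consist of the exceptional terms.

Such a polymer has $O=1$ unless the bonds are $F_nB_n$ and $B_nF_{n+1}$, and
there is no reset of $A_nB_n$ between the two exchanges. In that case, the second
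exchange produces $P_{n,n+1}$ by Rule 3, and the next reset produces a scalar.
Its value follows from the formula $P=\frac12+2\,{\bf S}\cdot{\bf S}'$, which
gives
$$
\iota^*\,(-P_{B_nF_{n+1}})\,(-P_{F_nB_n})\,\iota\ =\
\frac14+{\bf S}_n\cdot{\bf S}_{n+1}\ =\ \frac12-\Pi_{n,n+1}.
$$
The other order of the two exchanges gives the same result.

We sum over the reset histories. In long slice $k$, the number $T\lambda_n$ is
the integral of $\exp(-2\int_t^{t'}J_n)$ over the two pure records, with times
$t<t'$, and with $t'$ in that long slice. The measure is non--negative. Keep only
pairs of distinct slices in long slice $k$ whose numbers differ by at most
$\eps^{-2+9\delta}$. For these, $\int_t^{t'}J_n\le1$. Hence
$$
T\lambda_n\ \ge\ a^{-C}\,\eps^8\,M\,\eps^{-2+9\delta}\ \ge\ \eps^{4.1}.
$$

\medskip\noindent{\bf Higher orders.}\quad
Let $s$ be the sum of the sizes of the supports in a term of $\mu_1$, and let
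$d$ be its number of projections. Since $(1-15\delta)\,2\sqrt5>4.4$, the terms
that cover a given long box have total variation at most $\eps^{4.4}$, even with
the factor $e^s2^d$.

Suppose a term contains $\Pi_{nn'}$, with $n<n'$, in long slice $k$. Then it
covers $(n,k)$, and $n'-n\le s$. The time of this projection has density at most
$d/T$. We write $P_{nn'}$ as a product of adjacent transpositions, using each at
most twice, and apply the Schwarz inequality. This gives
\begin{equation}\label{move}
\Pi_{nn'}\ \le\ 4\,(n'-n)\sum_{n\le i<n'}\Pi_{i,i+1}.
\end{equation}
The coefficient of $\Pi_{i,i+1}$ in the resulting bound for $Q(t)$ is at most
$$
\frac{C\,\eps^{4.4}}T\ \sum_{n\le i}\ \sup_{s>i-n,\ d}\ s\,d^2\,e^{-s}\,2^{-d}
\ \le\ \frac{C\,\eps^{4.4}}T .
$$
The factor $2^d$ also gives the bounds on the intensities. \ep

\section{The Estimate for the Remaining Spins}\label{S5}

Every projection in $\mu$ annihilates the registers of maximal spin $L/2$, so
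$\T\exp(\mu)$ is the identity there. We now show that it is a strict contraction
on every other spin subspace. The lists in $\mu_1$ extend over time, so we
enlarge the Hilbert space to remember the unfinished ones.

\begin{prop}\label{contract}
If $\xi\in{\cal K}$ has total spin $S$ and $a$ is large, then
$$
\|\T\exp(\mu)\,\xi\|\ \le\
\exp\Big(-\beta\,\eps^7\,\frac{L/2-S}{L^2}\Big)\ \|\xi\|.
$$
\end{prop}

\pf Call a list {\em open} at time $t$ if its first time is less than $t$ and
its last time is at least $t$. Let ${\cal C}$ be a finite family of open lists.
Take a family of lists that are finished before $t$. Apply their projections to
$\xi$ in time order, together with the projections of ${\cal C}$ that precede
$t$. Integrate over the finished family with respect to $\exp(\mu)$, and call
the result $\psi_t({\cal C})$. These vectors have spin $S$ and norm at most
$e^{\|\mu\|}\|\xi\|$.

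Let $\nu_t$ be the convolution exponential of the restriction of $|\mu_1|$ to
the open lists. It is a finite measure on the families ${\cal C}$. We put
$$
G(t)\ =\ \int\|\psi_t({\cal C})\|^2\,\nu_t(d{\cal C}).
$$
Then $G(0)=\|\xi\|^2$, and $G(\beta)=\|\T\exp(\mu)\xi\|^2$.

We compare $G(t+h)$ with $G(t)$. The intensities are bounded, so all the ways of
having two or more projections in $[t,t+h)$ contribute $O(h^2)$. The constant
may depend on $L$ and $\beta$. A single projection $\Pi$ can occur in four ways.
\begin{enumerate}
\item It forms a list by itself. To first order, this changes
$\|\psi\|^2$ by $2\,\mbox{Re}\int\|\Pi\psi\|^2\,d\mu$.
\item It is the first projection of a longer list. The newly opened list adds
$\int\|\Pi\psi({\cal C})\|^2\,d|\mu_1|$.
\item It is an intermediate projection of an open list. This does not increase
the norm.
\item It is the last projection of an open list $l$. This removes
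$\int\|\psi({\cal C}\cup l)\|^2\,d|\mu_1|(l)$, and adds
$\int\Pi\,\psi({\cal C}\cup l)\,d\mu_1(l)$ to $\psi({\cal C})$. The resulting
cross term is at most
$$
\int\Big(\,\|\Pi\psi({\cal C})\|^2+\|\psi({\cal C}\cup l)\|^2\,\Big)\,
d|\mu_1|(l).
$$
Its second part cancels against the term that was removed.
\end{enumerate}
Adding these contributions, we see that $G(t+h)-G(t)$ is at most
$$
2\int_t^{t+h}\!dt'\int\Big\langle\psi_t({\cal C}),\
\Big(Q(t')-\sum_n\lambda_n(t')\,\Pi_{n,n+1}\Big)\,\psi_t({\cal C})\Big\rangle\,
\nu_t(d{\cal C})\ +\ O(h^2).
$$
By Proposition \ref{strong}, the operator in parentheses is at most
$-\frac12\eps^{4.1}\,T^{-1}\sum_n\Pi_{n,n+1}$.

On the subspace of spin $S$,
$$
\sum_{n<n'}\Pi_{nn'}\ =\ \frac12\Big(\frac L2-S\Big)\Big(\frac L2+S+1\Big)
\ \ge\ \frac L4\Big(\frac L2-S\Big).
$$
By (\ref{move}), the left side is at most $L^3\sum_n\Pi_{n,n+1}$. Therefore
$\sum_n\Pi_{n,n+1}\ge(L/2-S)/(4L^2)$. Since $\eps^{4.1}/T\ge8\,\eps^7$ for large
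$a$, Gronwall's inequality completes the proof. \ep

\noindent{\bf Proof of Theorem \ref{main}}\quad
By Propositions \ref{paths} and \ref{strong}, for $\beta\in T\mathbb N$,
$$
\langle\Psi_{\iota\xi},\,e^{-\beta H}\,\Psi_{\iota\xi}\rangle\ =\
Z\,Z'\ \langle\xi,\T\exp(\mu)\,\xi\rangle ,
$$
where $ZZ'$ does not depend on $\xi$. First take all the registers up. Then
$\Psi_{\iota\xi}$ has spin $L/2$, and the inner product on the right equals 1.
Hence
$$
0\ \le\ Z\,Z'\ \le\ C_\Phi\,e^{-\beta E(L/2)},
$$
with $C_\Phi$ independent of $\beta$.

Next, take $\xi$ of spin $S<L/2$, apply Proposition \ref{contract}, and let
$\beta\to\infty$. We conclude that the spectral measure of $\Psi_{\iota\xi}$ is
supported in $[E_*,\infty)$, where
$$
E_*\ =\ E(L/2)+\eps^7\,(L/2-S)/L^2 .
$$
This also holds when $g=0$. By subtraction in (\ref{trial}), it holds for the
antisymmetrization of $g\otimes\iota\xi$, for every bounded $g\ge0$ of compact
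support.

These vectors span a dense subspace of the fermionic states of spin $S$. Indeed,
permuting the variables of $g$ is equivalent, up to a sign, to permuting the
spins of $\iota\xi$. The group $S_N\times SU(2)$ acts irreducibly on the spin $S$
subspace of $(\mathbb C^2)^{\otimes N}$, so the vectors $P_\pi\iota\xi$ span that
subspace. Therefore $E(S)\ge E_*$. Since $L/2=N/6$, the theorem follows. \ep

\end{document}
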